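\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\num}{\mathrm{num}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\cusp}{\mathrm{sc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Spd}{Spd}
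\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cInd}{c-Ind}

\title{Supercuspidal parameters occur only in the middle degree of $\ell$-adic cohomology of local shtuka towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $\ell$-adic cohomology of the towers of local shtukas for an arbitrary connected reductive group over a non-archimedean local field. We show that a representation with supercuspidal Fargues--Scholze parameter can occur as a subquotient only in the middle degree. More generally, all Hecke operators are t-exact on the supercuspidal part of the category of sheaves on $\Bun_G$. The argument is local. It combines motivic sheaves with complex conjugation of the coefficients.
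\end{abstract}

\section{Introduction}
Fix a non-archimedean local field $F$ of any characteristic, with residue field $\F_q$ of characteristic $p$, and a connected reductive group $G$ over $F$. To a basic element $b$ of the Kottwitz set $B(G)$ and a dominant cocharacter $\mu$ one attaches a tower $(\Sht_{G,b,\mu,K})_K$ of moduli spaces of local shtukas, indexed by the compact open subgroups $K$ of $G(F)$. When non-empty, these spaces have dimension $d=\langle 2\rho_G,\mu\rangle$. Among such towers are the Lubin--Tate tower and all basic local Shimura varieties.

Fix a prime $\ell\neq p$. The $k$th compactly supported intersection cohomology of the tower is a smooth $\overline{\Q}_\ell$-representation $H^k_{G,b,\mu}$ of $G(F)\times G_b(F)$, where $G_b$ is the inner form of $G$ defined by $b$ (Definition \ref{defn:H}). The Kottwitz conjecture describes the contribution of supercuspidal $L$-packets to the alternating sum of these representations (see \cite{HKW}). One expects in addition that the whole contribution lies in degree $d$. Since Fargues and Scholze \cite{FS} attach a semisimple $L$-parameter to every irreducible smooth representation, this expectation can be formulated for every $G$. We prove it.

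\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $F$, $G$, $\mu$ and the basic element $b$ be arbitrary. If $k\neq d$, then no irreducible subquotient of $H^k_{G,b,\mu}$, for the action of either $G(F)$ or $G_b(F)$, has a supercuspidal Fargues--Scholze parameter.
\end{thm}

We deduce this from the t-exactness of Hecke operators at supercuspidal parameters, which is predicted by \cite[Conjecture X.2.2]{FS}.

For $\GL_n$, every supercuspidal representation has a supercuspidal parameter (\cite[Theorem IX.7.4]{FS}). So for $\mu=(1,0,\ldots,0)$, Theorem \ref{thm:intro} gives, by Poincar\'e duality, the non-cuspidality theorem for the Lubin--Tate tower. That theorem is due to Boyer and Faltings, and Mieda \cite{Mieda} found a local proof of it. Ito and Mieda \cite{IM} extended the local method to $\mathrm{GSp}_4$, where it confines the supercuspidal representations to three degrees.

The closest earlier result is Hansen's \cite[Theorem 1.1]{Hansen}. It gives concentration in the middle degree for those local Shimura varieties which uniformize the basic locus of a global Shimura variety. Results for $\GL_n$ with arbitrary $\mu$ and for several classical groups can be found in \cite{Hansen,ALB,Hamann,BMHN,Peng,ShenWu}; they too depend on global input. Hansen observed that his uniformization hypothesis could be removed if local Shimura varieties were Stein. This is his Conjecture 1.10, known only in special cases (see \cite{Yang} for recent progress). Theorem \ref{thm:intro} needs neither uniformization, nor the Stein property, nor a classical local Langlands correspondence. It covers, for instance, all exceptional groups, wildly ramified groups, non-minuscule $\mu$, and fields of positive characteristic.

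The idea is as follows. Suppose that a Hecke operator $T_V$ carries $\pi$ to a complex containing $\sigma$ in a top degree $a>0$. Reversing the Hecke correspondence, we find that $T_{V^\vee}\sigma^\vee$ contains $\pi^\vee$ in degree $a$. For unitary representations the contragredient is the complex conjugate. So if the coefficients may be conjugated, then $T_{V^\vee}\sigma$ contains $\pi$ in degree $a$, and $(T_{V^\vee}T_V)^n\pi$ contains $\pi$ in degree at least $2na$. But the centralizer of a supercuspidal parameter is finite modulo the center, and this bounds the degrees independently of $n$.

Complex conjugation does not act on $\ell$-adic sheaves, so we use Scholze's motivic version \cite{Sch2} of \cite{FS}. A difficulty remains: the $\ell$-adic Betti numbers of a motive are not known to be invariant under conjugation of its coefficients. We therefore run the argument in a realization built from numerical motives, whose Betti numbers are invariant and bound the $\ell$-adic ones from above. The action of representations of the centralizer comes from \cite[Section X.2]{FS} (see also \cite{HJ}). Duality and convolution have been applied to these cohomology groups before, for example in \cite{Hansen,Imai}. What we add is the use of conjugation and of the numerical realization.

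The paper is arranged as follows. Section 2 constructs the numerical realization. Section 3 collects the results on local shtukas and Hecke operators that we use, and ends with the precise form of the main theorem. Section 4 contains its proof.

\medbreak
\noindent\textbf{Convention}\quad
We put $\F=\overline{\F}_q$ and $\Lambda=\overline{\Q}_\ell$, and fix $\sqrt{q}\in\Lambda$ and a field isomorphism $\Lambda\cong\mathbb{C}$. A bar denotes extension of scalars along complex conjugation. Derived categories are stable $\infty$-categories, and $D(H,R)$ is the derived category of smooth representations of $H$ over $R$.

\section{Complements on motives}
For a $\Z[1/p]$-algebra $R$, let $\cM_R$ be the category of \'etale Voevodsky motives over $\F$ with coefficients in $R$. If a power of $\ell$ kills $R$, then $\cM_R=D(R)$. Put $\cM=\cM_\Lambda$, and let $\cM^c$ be its subcategory of compact objects, which are also the dualizable ones. Since $\cM$ is obtained from $\cM_\Q$ by extension of scalars, it has a conjugate-linear autoequivalence $M\mapsto\overline{M}$. The $\ell$-adic realization $r_\ell\colon\cM^c\to D(\Lambda)$ is obtained by extension of scalars from the functor $M\mapsto\varprojlim_n M/\ell^n$ on compact integral motives (\cite[Section 7.2]{CD}).

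Let $\mathrm{CH}$ and $\mathrm{NM}$ be the categories of Chow motives and of numerical motives over $\F$ with coefficients in $\Lambda$. We write $H^*_\ell$ for $\ell$-adic cohomology on $\mathrm{CH}$. By \cite{KM}, the K\"unneth projectors of a smooth projective variety over $\F$ are classes of cycles with rational coefficients. Thus every $P\in\mathrm{CH}$ has endomorphisms $\kappa^j_P$ inducing the projectors onto the $H^j_\ell(P)$, and their conjugates do the same for $\overline{P}$. They define a tensor grading of $\mathrm{NM}$.

By \cite[Theorem 1, Corollary 2]{Jannsen}, $\mathrm{NM}$ is semisimple abelian, and it becomes Tannakian when its commutativity constraint is modified by the signs of this grading. It has a fiber functor over $\Lambda$. Indeed, it is an increasing union of countably many finitely generated Tannakian subcategories. Each of them has a fiber functor over the algebraically closed field $\Lambda$, unique up to isomorphism (\cite{Deligne}), so these functors can be chosen compatibly. We obtain a $\Lambda$-linear symmetric monoidal functor $H^*_\num$ from $\mathrm{CH}$ to finite-dimensional graded vector spaces with the Koszul sign rule. It factors through $\mathrm{NM}$, and $\kappa_P^j$ acts as the projector onto $H^j_\num(P)$.

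\begin{lem}\label{lem:rank}
For a morphism $f\colon P\to Q$ in $\mathrm{CH}$ and an integer $j$, we have
\begin{gather*}
\dim H^j_\ell(P)=\dim H^j_\num(P)=\dim H^j_\num(\overline{P}),\\
\rank H^j_\ell(f)\ge\rank H^j_\num(f)=\rank H^j_\num(\overline{f}).
\end{gather*}
\end{lem}

\begin{proof}
Symmetric monoidal functors preserve categorical traces. Hence for $u\in\End(P)$,
\[
\Tr\bigl(u;H^j_\ell(P)\bigr)=(-1)^j\Tr(\kappa^j_Pu)=\Tr\bigl(u;H^j_\num(P)\bigr).
\]
Replacing $(P,u)$ by $(\overline{P},\overline{u})$ conjugates the middle term. Taking $u=1$ gives the first line.

Put $s=\rank H^j_\num(f)$. As $\mathrm{NM}$ is semisimple, there is $g\colon Q\to P$ such that $fgf$ is numerically equivalent to $f$. Then $u=gf$ acts on $H^j_\num(P)$ as an idempotent of rank $s$. So $\Tr(u^m;H^j_\ell(P))=s$ for all $m\ge1$. It follows that $H^j_\ell(u)$ has the eigenvalue $1$ with multiplicity $s$, whence $\rank H^j_\ell(f)\ge s$. Finally, using $\overline{g}$ for $\overline{f}$, we get $\rank H^j_\num(\overline{f})=\Tr(\overline{u};H^j_\num(\overline{P}))=\overline{s}=s$.
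\end{proof}

\begin{prop}\label{prop:omega}
There is a colimit-preserving $\Lambda$-linear symmetric monoidal functor $\omega\colon\cM\to D(\Lambda)$ with $\omega(\Lambda(1))\cong\Lambda$ such that, for all $M\in\cM^c$ and all $k$,
\[
\dim H^k(r_\ell M)\le\dim H^k(\omega M)=\dim H^k(\omega\overline{M}).
\]
\end{prop}

\begin{proof}
The category $\cM^c$ carries a bounded weight structure, compatible with tensor products, whose heart has homotopy category $\mathrm{CH}$ (\cite{Bon1,Bon2}). By \cite{Aoki}, the weight complex functor $\cM^c\to K^b(\mathrm{CH})$ is an exact symmetric monoidal functor of $\infty$-categories. Compose it with $H^*_\num$, take the total complex, and extend to $\cM$ by colimits. This defines $\omega$. The Lefschetz motive $\Lambda(-1)[-2]$ goes to a line in degree $2$, so $\omega(\Lambda(1))\cong\Lambda$.

Let $(P^\bullet,\partial^\bullet)$ be a weight complex of $M$. By construction,
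\[
\dim H^k(\omega M)=\sum_{i+j=k}\bigl(\dim H^j_\num(P^i)-\rank H^j_\num(\partial^i)-\rank H^j_\num(\partial^{i-1})\bigr).
\]
Conjugation preserves the weight structure, so $\overline{P}{}^\bullet$ is a weight complex of $\overline{M}$. The equality now follows from Lemma \ref{lem:rank}.

For the inequality, consider the weight spectral sequence $E_1^{i,j}=H^j_\ell(P^i)\Rightarrow H^{i+j}(r_\ell M)$, whose first differential is $H^j_\ell(\partial^i)$ (\cite[Theorem 2.3.2]{Bon1}). The number $\sum_{i+j=k}\dim E_2^{i,j}$ is the sum above with $H_\ell$ in place of $H_\num$. By Lemma \ref{lem:rank}, it is at most $\dim H^k(\omega M)$.
\end{proof}

\section{Review of local shtukas and Hecke operators}
We begin with the $\ell$-adic theory of \cite{FS}. Let $\Bun_G$ be the stack over $\F$ of $G$-bundles on the Fargues--Fontaine curve, and put $\cD_\lis=D_\lis(\Bun_G,\Lambda)$. For $b\in B(G)$, let $i_b\colon\Bun_G^b\to\Bun_G$ be the corresponding stratum. Its category of sheaves is $D(G_b(F),\Lambda)$. If $b$ is basic, then $i_b$ is an open immersion and $\Bun_G^b=[*/G_b(F)]$. An object $\cF$ is compact if and only if every $i_b^*\cF$ is compact and almost all of them vanish (\cite[Section VII.7]{FS}). By Bernstein's theorems, the compact objects of $D(G_b(F),\Lambda)$ are the bounded complexes with finitely generated cohomology.

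Let $\hG$ be the dual group over $\Lambda$. Write $V_\mu$ for its irreducible representation of highest weight $\mu$, and define $\mu^*$ by $V_{\mu^*}\cong V_\mu^\vee$. The scheme $Z^1=Z^1(W_F,\hG)$ of $L$-parameters is a disjoint union of affine schemes of finite type. Its closed $\hG$-orbits are the conjugacy classes of semisimple parameters (\cite[Chapter VIII]{FS}). Put $\cZ=\cO(Z^1)^{\hG}$.

Perfect complexes on $Z^1/\hG$ act on $\cD_\lis$ (\cite[Corollary X.1.3]{FS}). For a representation $V$ of $\hG$, the bundle $V\otimes\cO$ acts by the Hecke operator $T_V$, which preserves colimits and compact objects. Each $f\in\cZ$ gives a natural endomorphism $f_\cF$ of every object $\cF$. As for any such action, $T_{V^\vee}$ is both left and right adjoint to $T_V$, and
\begin{equation}\label{eq:formal}
T_{W\otimes V}\cong T_WT_V,\qquad f_{T_V\cF}=T_V(f_\cF).
\end{equation}

On the stratum $b$, the function $f$ acts through an element $z_b(f)$ of the Bernstein center of $G_b(F)$. Let $x=(b,\pi)$, where $\pi$ is an irreducible smooth representation of $G_b(F)$, taken up to isomorphism. Its parameter $\varphi_x$ is the semisimple parameter such that $z_b(f)$ acts on $\pi$ by $f(\varphi_x)$ for all $f$. It is the composite of the Fargues--Scholze parameter of $\pi$ with a twisted Levi embedding ${}^LG_b\to{}^LG$, which is the usual identification if $b$ is basic (\cite[Theorem IX.7.2]{FS}). Fargues--Scholze parameters are compatible with twists, central characters, contragredients and parabolic induction (\cite[Theorem I.9.6]{FS}).

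\begin{defn}
A semisimple parameter $\varphi$ with centralizer $S_\varphi\subset\hG$ is \emph{supercuspidal} if $S_\varphi/Z(\hG)^{W_F}$ is finite. We write $\Pi_\varphi$ for the set of pairs $x$ with $\varphi_x=\varphi$.
\end{defn}

A supercuspidal $\varphi$ factors through no proper Levi subgroup. So if $(b,\pi)\in\Pi_\varphi$, then $b$ is basic and $\pi$ is supercuspidal. The supercuspidal parameters form a union of connected components of $Z^1/\hG$ (\cite[Section X.2]{FS}, where they are called elliptic). Let $e\in\cZ$ be the corresponding idempotent and $\cD_\lis^\cusp$ the direct factor of $\cD_\lis$ that it defines. This factor is stable under every $T_V$. As $z_b(e)=0$ for non-basic $b$, we have
\[
\cD_\lis^\cusp=\prod_{b\text{ basic}}z_b(e)D(G_b(F),\Lambda).
\]
We give it the standard t-structure, which here agrees with the perverse one.

Let $C$ be a completed algebraic closure of $F$. Let $h\colon\Hck\to\Spd C$ be the Hecke stack with one leg at the point given by $C$, and $p_1,p_2\colon\Hck\to\Bun_G$ its projections. Let $A$ be the maximal split central torus of $G$, and $A'$ the maximal split torus quotient. Fix a uniformizer $\varpi$ and put $\Xi=\{\lambda(\varpi)\mid\lambda\in X_*(A)\}$. For basic $b$, this is a discrete cocompact subgroup of the center of $G_b(F)$.

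\begin{lem}\label{lem:twist}
Let $\chi$ be an unramified character of $A'(F)$. There is a rank one local system $L_\chi$ on $\Bun_G$ whose restriction to the stratum $b$ is the pull-back of $\chi$ to $G_b(F)$, and $T_V(\cF\otimes L_\chi)\cong T_V(\cF)\otimes L_\chi$ for all $V$ and all $\cF\in\cD_\lis$.
\end{lem}

\begin{proof}
The line bundle $\cO(1)$ gives an isomorphism $\Bun_{A'}\cong X_*(A')\times[*/A'(F)]$. Let $L_\chi$ be the pull-back of $\chi$ along $\Bun_G\to\Bun_{A'}\to[*/A'(F)]$. A modification of $G$-bundles changes the induced $A'$-bundle by $\lambda_*\cO(\infty)$, where $\infty$ is the leg and $\lambda\in X_*(A')$ is locally constant. Over $\Spd C$ we have $\cO(\infty)\cong\cO(1)$. Hence $p_1^*L_\chi\cong p_2^*L_\chi$, and the projection formula gives the claim.
\end{proof}

We turn to the motivic theory of \cite{Sch1,Sch2}. For a $\Z[1/p]$-algebra $R$, put $\cD_R=\cD_{\mathrm{mot}}(\Bun_G,R)$, and put $\cD=\cD_\Lambda$. These categories belong to a six functor formalism whose value on the point is $\cM_R$. There is a K\"unneth equivalence
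\[
\cD_{\mathrm{mot}}(\Bun_G\times\Spd C,R)\cong\cD_R\otimes_{\cM_R}\cD_{\mathrm{mot}}(C,R).
\]
There is also an $\cM_R$-linear symmetric monoidal nearby cycle functor $\Psi\colon\cD_{\mathrm{mot}}(C,R)\to\cM_R$, defined over $\Z[1/p]$.

Let $\cS_\mu$ be the pull-back to $\Hck$ of the standard object of the motivic Satake category. This object is the zeroth perverse cohomology of the extension by zero of the constant sheaf, shifted by $\langle2\rho_G,\mu\rangle$, on the Schubert cell $\mu$. It is defined over $\Z[1/p]$. The involution $\mathrm{sw}$ exchanging the two bundles preserves the perverse t-structure and exchanges the cells $\mu$ and $\mu^*$. Thus $\mathrm{sw}^*\cS_\mu\cong\cS_{\mu^*}$. The motivic Hecke operator is the $\cM_R$-linear functor
\[
T_\mu\colon\cD_R\longrightarrow\cD_R,\qquad
T_\mu\cF=(\mathrm{id}\otimes\Psi)\,(p_2,h)_!\,(p_1^*\cF\otimes\cS_\mu).
\]
It commutes with colimits and with extension of the coefficient ring. We call $\cF\in\cD_R$ \emph{admissible} if $(i_b^*\cF)^K\in\cM_R$ is compact for every $b$ and every open pro-$p$ subgroup $K\subset G_b(F)$.

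\begin{thm}[Scholze]\label{thm:Scholze}\leavevmode
\begin{enumerate}
\item The excision triangles give a semiorthogonal decomposition of $\cD_R$ into the categories $\cD_{\mathrm{mot}}(\Bun_G^b,R)\cong\cM_R\otimes_{D(R)}D(G_b(F),R)$. An object $\cF$ is compact if and only if almost all $i_b^*\cF$ vanish and each lies in the thick subcategory generated by the objects $M\otimes\cInd_K^{G_b(F)}R$, with $M$ compact and $K$ open pro-$p$.
\item The functor $T_\mu$ preserves compact objects and admissible objects.
\item If a power of $\ell$ kills $R$, then $\cD_R=D_\lis(\Bun_G,R)$, and $T_\mu$ is the Hecke operator of \cite{FS} for the Weyl module of highest weight $\mu$.
\item Identify the Tate motives in $\cM$ with the quasi-coherent complexes on $B\mathbb{G}_m$. There is a stack $\Par_G$ over $B\mathbb{G}_m$, with fiber $Z^1/\hG$ and ring of functions $\cZ$, whose perfect complexes act on $\cD$ by $\cM$-linear functors, compatibly with the action of Tate motives. The functor $T_\mu$ is the action of a vector bundle that restricts to $V_\mu\otimes\cO$ on the fiber. A function $f\in\cZ$ acts on $i_{b!}\cInd_K^{G_b(F)}\Lambda$ by $z_b(f)$.
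\end{enumerate}
\end{thm}

\begin{proof}
Part i) is \cite[Theorem 3.1]{Sch2}, which also identifies the admissible objects with the suave (that is, universally locally acyclic) ones. Part ii) follows from the dualizability of $\cS_\mu$ for convolution, as in \cite[Theorem IX.2.2]{FS}. Part iii) is the comparison of the motivic and \'etale six functor formalisms in \cite[Section 2]{Sch2}.

Part iv) is the motivic spectral action of \cite[Sections 4--6]{Sch2}; with our coefficients, the passage from Hecke operators to this action is the formal argument of \cite[Theorem X.1.1]{FS}. The last sentence is the comparison that proves \cite[Theorem 1.2]{Sch2}. That theorem is stated for $b=1$, but the stratum plays no role. An integral excursion operator gives an element of the integral Hecke algebra of $(G_b(F),K)$, and this element agrees with the one of \cite{FS} modulo every power of $\ell$.
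\end{proof}

\begin{defn}\label{defn:H}
Let $b$ be basic and $d=\langle2\rho_G,\mu\rangle$. For a compact open subgroup $K\subset G(F)$, put
\[
H^k_{G,b,\mu,K}=H^{k-d}\bigl(i_b^*T_{V_\mu}i_{1!}\cInd_K^{G(F)}\Lambda\bigr),
\qquad H^k_{G,b,\mu}=\varinjlim_KH^k_{G,b,\mu,K}.
\]
\end{defn}

By \cite[Section IX.3]{FS}, $H^k_{G,b,\mu,K}$ is the compactly supported intersection cohomology of $\Sht_{G,b,\mu,K}$ over $C$, indexed so that $d$ is the middle degree. For minuscule $\mu$ it is $H^k_c(\Sht_{G,b,\mu,K,C},\Lambda)$. Some authors replace $\mu$ by $\mu^*$ here, which does not affect our statements.

Here is our result in its full form.

\begin{thm}\label{thm:main}
Let $G$ be any connected reductive group over $F$.
\begin{enumerate}
\item For every finite-dimensional algebraic representation $V$ of $\hG$, the functor $T_V$ is t-exact on $\cD_\lis^\cusp$.
\item Let $b$ be basic and $k\neq d$. Neither as a $G(F)$-representation nor as a $G_b(F)$-representation does $H^k_{G,b,\mu}$ have an irreducible subquotient with supercuspidal parameter.
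\item Let $b$ be basic and $\sigma$ an irreducible smooth representation of $G_b(F)$ with supercuspidal parameter. For every $K$, we have $\Ext^j_{G_b(F)}(H^k_{G,b,\mu,K},\sigma)=0$ unless $(j,k)=(0,d)$.
\end{enumerate}
\end{thm}

\begin{rem}
By iii), for such $\sigma$ the alternating sum of Ext groups in the Kottwitz conjecture, which is computed in \cite{HKW}, reduces to a single term. Note that our hypothesis is on the parameter; for general $G$ it is stronger than supercuspidality of the representation. We make no claim about torsion coefficients.
\end{rem}

\section{Proof of the main theorem}
Most of the proof takes place in the category
\[
\cD_\omega=\cD\otimes_{\cM,\omega}D(\Lambda),
\]
where $\omega$ is the functor of Proposition \ref{prop:omega}. Colimit-preserving $\cM$-linear functors, and $\cM$-linear transformations and adjunctions between them, pass to this base change. By Theorem \ref{thm:Scholze} i), we thus have functors $i_b^*$ and $i_{b!}$ between $\cD_\omega$ and $D(G_b(F),\Lambda)$, together with the excision triangles. For basic $b$, the functor $i_{b!}$ is fully faithful and left adjoint to $i_b^*$.

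Since $\omega(\Lambda(1))\cong\Lambda$, the restriction of $\omega$ to Tate motives is the pull-back along the $\Lambda$-point of $B\mathbb{G}_m$. So by Theorem \ref{thm:Scholze} iv), perfect complexes on $Z^1/\hG$ act on $\cD_\omega$. We again write $T_V$ for the action of $V\otimes\cO$. Then $T_{V_\mu}$ is the base change of $T_\mu$, the functor $T_{V^\vee}$ is adjoint to $T_V$ on both sides, and \eqref{eq:formal} holds.

\begin{lem}\label{lem:center}
For $\cF\in\cD_\omega$ and $f\in\cZ$, the endomorphism $f_\cF$ acts on $H^k(i_b^*\cF)$ by $z_b(f)$.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of an open substack in which $\Bun_G^b$ is closed. The maps $\cF\leftarrow j_!j^*\cF\to i_{b!}i_b^*\cF$ become isomorphisms under $i_b^*$. By naturality we may therefore assume $\cF=i_{b!}i_b^*\cF$. Every element of $H^k(i_b^*\cF)$ lies in the image of a map $\cInd_K^{G_b(F)}\Lambda[-k]\to i_b^*\cF$ for some open pro-$p$ subgroup $K$. By naturality again, we are reduced to $\cF=i_{b!}\cInd_K^{G_b(F)}\Lambda$. This case is the base change of the last assertion of Theorem \ref{thm:Scholze} iv).
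\end{proof}

Until the end of Proposition \ref{prop:l-adic}, we fix a supercuspidal parameter $\varphi$ such that $\Xi$ acts trivially on some member of $\Pi_\varphi$. By compatibility with central characters, $\Xi$ then acts trivially on all members. So for every $(b,\pi)\in\Pi_\varphi$, the supercuspidal representation $\pi$ has a central character of finite order. In particular it is unitary:
\begin{equation}\label{eq:unitary}
\overline{\pi}\cong\pi^\vee.
\end{equation}

\begin{defn}
For $x=(b,\pi)\in\Pi_\varphi$, put $X_x=i_{b!}\pi\in\cD_\omega$. Let $\cC_\varphi\subset\cD_\omega$ be the full stable subcategory generated by the $X_x$.
\end{defn}

Thus $\cC_\varphi$ is the direct sum, over basic $b$, of the categories of bounded complexes in $D(G_b(F),\Lambda)$ whose cohomology has finite length and has all its constituents in $\Pi_\varphi$. It carries the standard t-structure. Non-isomorphic irreducible supercuspidal representations are separated by the Bernstein center, so all Ext groups between them vanish. Hence every $\cF\in\cC_\varphi$ is canonically a finite sum $\bigoplus_y\cF_y$, where the cohomology of $\cF_y$ has no constituent other than $y$. The functors $\cF\mapsto\cF_y$ preserve distinguished triangles and are t-exact.

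\begin{prop}\label{prop:stable}
Every $T_V$ preserves $\cC_\varphi$.
\end{prop}

\begin{proof}
It suffices to show that $\cF=T_{V_\mu}X_x$ lies in $\cC_\varphi$, for $x=(b,\pi)\in\Pi_\varphi$. The object $i_{b!}\pi$ of $\cD$ is compact and admissible, hence so is $T_\mu i_{b!}\pi$. Apply $\omega$, which sends compact motives to perfect complexes. We find that $\cF$ is a finite extension of the objects $i_{b'!}i_{b'}^*\cF$, and that each $i_{b'}^*\cF$ is bounded with finitely generated admissible cohomology. Such representations have finite length.

By Lemma \ref{lem:center}, $f\in\cZ$ acts on $X_x$ by the scalar $f(\varphi)$. By \eqref{eq:formal}, it acts on $\cF$ by the same scalar. Using Lemma \ref{lem:center} once more, we see that $(b',\sigma)\in\Pi_\varphi$ for every constituent $\sigma$ of the cohomology of $i_{b'}^*\cF$. In particular, $i_{b'}^*\cF=0$ for non-basic $b'$.
\end{proof}

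\begin{defn}
For $x,y\in\Pi_\varphi$, put
\[
a_V(x,y)=\sup\bigl\{k\bigm|H^k\bigl((T_VX_x)_y\bigr)\neq0\bigr\}\in\Z\cup\{-\infty\}.
\]
\end{defn}

We shall show that these numbers are superadditive, bounded and symmetric. The boundedness rests on the next lemma, a version for $\cD_\omega$ of an observation in \cite[Section X.2]{FS}.

\begin{lem}\label{lem:summand}
Let $V$ and $W$ be representations of $\hG$ such that $V|_{S_\varphi}$ is a direct summand of $W|_{S_\varphi}$. Then $T_VX_x$ is a direct summand of $T_WX_x$ for every $x\in\Pi_\varphi$.
\end{lem}

\begin{proof}
The orbit $\hG/S_\varphi$ of $\varphi$ is closed in a connected component of $Z^1$, and this component is affine. As $\hG$ is linearly reductive, the restriction map
\[
\bigl(\Hom(V,W)\otimes\cO(Z^1)\bigr)^{\hG}\longrightarrow
\bigl(\Hom(V,W)\otimes\cO(\hG/S_\varphi)\bigr)^{\hG}=\Hom_{S_\varphi}(V,W)
\]
is surjective. The same holds with $V$ and $W$ exchanged. So there are equivariant maps $\alpha\colon V\otimes\cO\to W\otimes\cO$ and $\beta\colon W\otimes\cO\to V\otimes\cO$ such that $\beta\alpha$ is the identity at $\varphi$.

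Put $f=\det(\beta\alpha)\in\cZ$, and let $\gamma$ be the adjugate of $\beta\alpha$. Then $\gamma\beta\alpha=f\cdot\mathrm{id}$ and $f(\varphi)=1$. The maps $T_VX_x\to T_WX_x\to T_VX_x$ induced by $\alpha$ and $\gamma\beta$ have composite $T_V(f_{X_x})$. This is the identity by Lemma \ref{lem:center}.
\end{proof}

\begin{prop}\label{prop:degrees}
Let $x,y,z\in\Pi_\varphi$.
\begin{enumerate}
\item We have $a_{W\otimes V}(x,z)\ge a_V(x,y)+a_W(y,z)$.
\item If $Z(\hG)$ acts trivially on $U$, then $a_{U^{\otimes n}}(x,x)$ is bounded above independently of $n\ge 1$.
\item We have $a_{V_\mu}(x,y)=a_{V_{\mu^*}}(y,x)$.
\item For every $V$, the object $T_VX_x$ is concentrated in degree $0$.
\end{enumerate}
\end{prop}

\begin{proof}
i) We may assume that $a=a_V(x,y)$ and $a'=a_W(y,z)$ are finite. Put $\cF=(T_VX_x)_y$. An irreducible quotient of $H^a(\cF)$ gives a distinguished triangle $\cF'\to\cF\to X_y[-a]$, in which $\cF'$ is a finite extension of objects $X_y[-k]$ with $k\le a$. Hence $(T_W\cF')_z$ lies in degrees $\le a+a'$. Therefore
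\[
H^{a+a'}\bigl((T_W\cF)_z\bigr)\longrightarrow H^{a'}\bigl((T_WX_y)_z\bigr)\neq0
\]
is surjective. Since $T_W\cF$ is a direct summand of $T_{W\otimes V}X_x$, the claim follows.

ii) The group $S_\varphi$ acts on every $U^{\otimes n}$ through the finite group $S_\varphi/Z(\hG)^{W_F}$. So there is an $m$ such that every irreducible representation of $S_\varphi$ occurring in some $U^{\otimes n}$ occurs in $W=\bigoplus_{j=1}^mU^{\otimes j}$. By Lemma \ref{lem:summand}, $T_{U^{\otimes n}}X_x$ is a direct summand of a finite sum of copies of $T_WX_x$. Thus $a_{U^{\otimes n}}(x,x)\le a_W(x,x)$.

iii) Write $x=(b,\pi)$ and $y=(b',\sigma)$. Let $\Gamma_c\colon\cD\to\cM$ be the $!$-push-forward to the point. For irreducible representations $\tau$ of $G_b(F)$ and $\tau'$ of $G_{b'}(F)$, put
\[
M_\mu(\tau,\tau')=\Gamma_c(i_{b'!}\tau'\otimes T_\mu i_{b!}\tau)\in\cM.
\]
The stack $[*/G_{b'}(F)]$ is cohomologically smooth, and a Haar measure trivializes its dualizing complex (\cite[Section 2]{Sch2}). Hence $M_\mu(\tau,\tau')$ is the object of derived $G_{b'}(F)$-coinvariants of $\tau'\otimes i_{b'}^*T_\mu i_{b!}\tau$. The coinvariants of $\tau'\otimes M\otimes\cInd_K^{G_{b'}(F)}\Lambda$ are $(\tau')^K\otimes M$. So Theorem \ref{thm:Scholze} i) and ii) show that $M_\mu(\tau,\tau')$ is compact.

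By the same description, the linear dual of $\omega M_\mu(\pi,\sigma^\vee)$ is
\[
R\Hom_{G_{b'}(F)}(i_{b'}^*T_{V_\mu}X_x,\sigma)=R\Hom\bigl((T_{V_\mu}X_x)_y,X_y\bigr).
\]
If $(T_{V_\mu}X_x)_y\neq0$, its top cohomology has $\sigma$ as a quotient, so the lowest cohomology of this complex is in degree $-a_{V_\mu}(x,y)$. In all cases we obtain
\begin{equation}\label{eq:top}
a_{V_\mu}(x,y)=\sup\bigl\{k\bigm|H^k\bigl(\omega M_\mu(\pi,\sigma^\vee)\bigr)\neq0\bigr\}.
\end{equation}

Next, base change and the projection formula give
\[
M_\mu(\tau,\tau')\cong\Psi\,h_!\bigl(p_1^*i_{b!}\tau\otimes p_2^*i_{b'!}\tau'\otimes\cS_\mu\bigr).
\]
Applying $\mathrm{sw}$, we get $M_\mu(\tau,\tau')\cong M_{\mu^*}(\tau',\tau)$. The functors in this formula and the object $\cS_\mu$ are defined with rational coefficients, so we also have $\overline{M_\mu(\tau,\tau')}\cong M_\mu(\overline{\tau},\overline{\tau'})$. Together with \eqref{eq:unitary}, these isomorphisms yield
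\[
\overline{M_\mu(\pi,\sigma^\vee)}\cong M_\mu(\pi^\vee,\sigma)\cong M_{\mu^*}(\sigma,\pi^\vee).
\]
Now iii) follows from \eqref{eq:top} and the equality in Proposition \ref{prop:omega}.

iv) We may assume $V=V_\mu$. Suppose that $a=a_V(x,y)>0$ for some $y$. Put $U=V^\vee\otimes V$, on which $Z(\hG)$ acts trivially. By i) and iii), $a_U(x,x)\ge2a$. By i) again, $a_{U^{\otimes n}}(x,x)\ge2na$ for all $n\ge1$. This contradicts ii). Hence $T_VX_x$ lies in degrees $\le0$, for all $V$ and all $x\in\Pi_\varphi$.

Suppose that the lowest non-zero cohomology of $T_VX_x$ is in a degree $k<0$. An irreducible subrepresentation of it gives a non-zero map $X_y[-k]\to T_VX_x$. By adjunction we get a non-zero map $T_{V^\vee}X_y[-k]\to X_x$ in $\cC_\varphi$. Its source lies in degrees $\le k<0$ and its target in degree $0$, which is impossible.
\end{proof}

We now return to $\ell$-adic sheaves.

\begin{prop}\label{prop:l-adic}
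For $x=(b,\pi)\in\Pi_\varphi$ and every $V$, the object $T_Vi_{b!}\pi$ of $\cD_\lis^\cusp$ is concentrated in degree $0$.
\end{prop}

\begin{proof}
We may assume $V=V_\mu$. Let $b'$ be basic and $K\subset G_{b'}(F)$ an open pro-$p$ subgroup. The motive $N=(i_{b'}^*T_\mu i_{b!}\pi)^K$ is compact by Theorem \ref{thm:Scholze} ii). By Proposition \ref{prop:degrees} iv), $\omega N=(i_{b'}^*T_VX_x)^K$ is concentrated in degree $0$. By Proposition \ref{prop:omega}, so is $r_\ell N$. It remains to identify $r_\ell N$ with the complex $(i_{b'}^*T_Vi_{b!}\pi)^K$ formed in $\cD_\lis$.

Being supercuspidal with central character of finite order, $\pi$ has a model $\pi_E$ over a number field $E\subset\Lambda$ (\cite[II.4]{Vigneras}). We may assume $\sqrt{q}\in E$. Let $R\subset E$ be the valuation ring of the $\ell$-adic valuation of $\Lambda$, and $\widehat{R}\subset\Lambda$ its completion. Embed $\pi_E$ in $C_c^\infty(G_b(F)/\Xi,E)$ by matrix coefficients, and let $\pi_R$ consist of the $R$-valued functions in $\pi_E$. This is a $G_b(F)$-stable submodule that spans $\pi_E$. Its invariants under any open pro-$p$ subgroup are finite free over $R$.

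Consider
\[
N_R=(i_{b'}^*T_\mu i_{b!}\pi_R)^K\in\cM_R,\qquad
L=\bigl(i_{b'}^*T_Vi_{b!}(\pi_R\otimes_R\widehat{R})\bigr)^K\in D(\widehat{R}),
\]
where $L$ is formed in $D_\lis(\Bun_G,\widehat{R})$ using the Weyl module. The motive $N_R$ is compact by Theorem \ref{thm:Scholze} ii), and $N=N_R\otimes_R\Lambda$. The complex $L$ is perfect, because Hecke operators preserve universally locally acyclic objects (\cite[Proposition VII.7.9, Theorem IX.2.2]{FS}). Theorem \ref{thm:Scholze} iii) gives compatible isomorphisms $N_R/\ell^n\cong L/\ell^n$. Therefore
\[
r_\ell N\cong\bigl(\varprojlim_nN_R/\ell^n\bigr)\otimes_{\widehat{R}}\Lambda
\cong L\otimes_{\widehat{R}}\Lambda\cong(i_{b'}^*T_Vi_{b!}\pi)^K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in $\cD_\lis^\cusp$. Let $(b,\sigma)$ be any pair with supercuspidal parameter. The map $A\to A'$ is an isogeny, so $\Xi$ embeds in the quotient of $A'(F)$ by its maximal compact subgroup. Hence there is an unramified character $\chi$ of $A'(F)$ such that $\Xi$ acts trivially on $\sigma\otimes\chi$. The parameter of $\sigma\otimes\chi$ is again supercuspidal. By Proposition \ref{prop:l-adic} and Lemma \ref{lem:twist}, $T_Vi_{b!}\sigma$ is concentrated in degree $0$ for every $V$.

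Now let $b_0$ be basic, $K\subset G_{b_0}(F)$ a compact open subgroup, and $P=z_{b_0}(e)\cInd_K^{G_{b_0}(F)}\Lambda$. This representation is finitely generated and projective. By adjunction, for $j\neq0$ we have
\begin{equation}\label{eq:ext}
\Hom\bigl(T_Vi_{b_0!}P,i_{b!}\sigma[j]\bigr)
=\Hom_{G_{b_0}(F)}\bigl(P,H^j(i_{b_0}^*T_{V^\vee}i_{b!}\sigma)\bigr)=0.
\end{equation}
The object $T_Vi_{b_0!}P$ is compact. If it is non-zero, let $m$ be its top degree. Its $m$th cohomology is finitely generated, so it has an irreducible quotient $\sigma$ on some stratum $b$. This gives a non-zero map $T_Vi_{b_0!}P\to i_{b!}\sigma[-m]$, and \eqref{eq:ext} forces $m=0$.

The objects $i_{b_0!}P$ generate the part of $\cD_\lis^\cusp$ in degrees $\le0$ under colimits. Thus every $T_V$ is right t-exact. Being right adjoint to $T_{V^\vee}$, it is also left t-exact. This proves i).

By \eqref{eq:formal}, we have
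\[
z_b(e)H^k_{G,b,\mu,K}=H^{k-d}\bigl(i_b^*T_{V_\mu}i_{1!}\,z_1(e)\cInd_K^{G(F)}\Lambda\bigr).
\]
By i), this vanishes for $k\neq d$. The complementary summand of $H^k_{G,b,\mu,K}$ does not contribute to the Ext groups in iii). So iii) follows from \eqref{eq:ext} with $b_0=1$.

Finally, let $k\neq d$. Passing to the limit over $K$, we see that $z_b(e)$ kills
\[
H^k_{G,b,\mu}=H^{k-d}\bigl(i_b^*T_{V_\mu}i_{1!}C_c^\infty(G(F),\Lambda)\bigr).
\]
This gives ii) for $G_b(F)$. Of the two translation actions of $G(F)$ on $C_c^\infty(G(F),\Lambda)$, one is used to form the sheaf, and the other induces the action on $H^k_{G,b,\mu}$. Supercuspidality of the parameter is preserved by contragredients, so $z_1(e)$ defines the same projector for both actions. By \eqref{eq:formal}, it therefore acts on $H^k_{G,b,\mu}$ as $z_b(e)$ does, that is, by zero. Since $z_1(e)$ is the identity on every irreducible representation with supercuspidal parameter, ii) holds for $G(F)$ as well.
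\end{proof}

\begin{thebibliography}{BMHN}
\bibitem[ALB]{ALB} J.~Ansch\"utz and A.-C.~Le Bras, \emph{Averaging functors in Fargues' program for $\GL_n$}, preprint, 2021.
\bibitem[Aok]{Aoki} K.~Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).
\bibitem[BMHN]{BMHN} A.~Bertoloni Meli, L.~Hamann and K.~H.~Nguyen, \emph{Compatibility of the Fargues--Scholze correspondence for unitary groups}, Math. Ann. 390 (2024).
\bibitem[Bon1]{Bon1} M.~Bondarko, \emph{Weight structures vs.\ t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
\bibitem[Bon2]{Bon2} M.~Bondarko, \emph{$\Z[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011).
\bibitem[CD]{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).
\bibitem[Del]{Deligne} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
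\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Ham]{Hamann} L.~Hamann, \emph{Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, Compos. Math. (2025).
\bibitem[Han]{Hansen} D.~Hansen, \emph{On the supercuspidal cohomology of basic local Shimura varieties}, preprint version.
\bibitem[HJ]{HJ} D.~Hansen and C.~Johansson, \emph{A note on the cohomology of moduli spaces of local shtukas}, Bull. Lond. Math. Soc. 57 (2025), 3709--3729.
\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha and J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[Ima]{Imai} N.~Imai, \emph{Convolution morphisms and Kottwitz conjecture}, preprint.
\bibitem[IM]{IM} T.~Ito and Y.~Mieda, \emph{Cuspidal representations in the $\ell$-adic cohomology of the Rapoport--Zink space for $\mathrm{GSp}(4)$}, preprint, 2010.
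\bibitem[Jan]{Jannsen} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).
\bibitem[KM]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[Mie]{Mieda} Y.~Mieda, \emph{Non-cuspidality outside the middle degree of $\ell$-adic cohomology of the Lubin-Tate tower}, Adv. Math. 225 (2010).
\bibitem[Pen]{Peng} H.~Peng, \emph{Fargues--Scholze parameters and torsion vanishing for special orthogonal and unitary groups}, preprint.
\bibitem[Sch1]{Sch1} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem[Sch2]{Sch2} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[SW]{ShenWu} X.~Shen and P.~Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.
\bibitem[Vig]{Vigneras} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, Birkh\"auser, 1996.
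\bibitem[Yan]{Yang} J.~Yang, \emph{Steinness of the basic $\GL_n$ local Shimura tower in odd rank}, arXiv:2609.22921.
\end{thebibliography}

\end{document}
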